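\documentclass[a4paper,12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\myeq}{\overset{\mathrm{def}}{=}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\btheta}{\boldsymbol{\theta}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\fr}[1]{\left|\left\langle #1\right\rangle\right|}
\newcommand{\sep}{\;:\;}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
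\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{Failure of Littlewood's Conjecture on a Cone of Weights over Number Fields and Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Littlewood's conjecture says that no pair of real numbers is badly approximable uniformly for all weights. By a theorem of Einsiedler, Katok and Lindenstrauss, already the pairs which are uniformly badly approximable for some interval of weights form a set of dimension zero. We show that over every cubic number field such pairs exist, and that they have at least one third of the full Hausdorff dimension. Likewise, over every quadratic field there is a set of $\theta$ of positive dimension for which $|N|\cdot|N|_p\cdot\fr{N\theta}$ is bounded from below on the range $|N|_p\geq|N|^{-\eta}$. The proof extends to higher dimensions, and to $\Fq(t)$ in every characteristic.
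\end{abstract}

\section{Introduction}
Let $\fr{\theta}$ stand for the distance from a real number $\theta$ to $\ZZ$. A \textit{weight} in dimension $d$ is a vector $\br=(r^1,\ldots,r^d)$ of non negative numbers whose sum is $1$. The \textit{approximation constant} of $\btheta\in\RR^d$ with weight $\br$ is
\begin{equation}\label{eq:constant}
c_{\br}(\btheta,\mathbf{0})\myeq\inf_{N\neq0}\max_{1\leq i\leq d}|N|^{r^i}\fr{N\theta^i}.
\end{equation}
This is the inhomogeneous constant considered by Bank, Nesharim and Pedersen \cite{BNP}, taken at the target $\mathbf{0}$. We say that $\btheta$ is \textit{uniformly badly approximable} for a set of weights if \eqref{eq:constant} has a positive lower bound on that set.

A central question is how many weights one vector can serve. Littlewood's conjecture asserts that every real pair satisfies
\begin{equation}\label{eq:littlewood}
\inf_{N\neq0}|N|\cdot\fr{N\theta^1}\cdot\fr{N\theta^2}=0,
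\end{equation}
or equivalently, that no pair is uniformly badly approximable for all weights. Countably many weights can be served, by the solution of Schmidt's conjecture in \cite{BPV} and its strengthening in \cite{An}:
\begin{thm}\label{thm:An}
For any countable set of weights, the vectors $\btheta\in\RR^2$ with $c_{\br}(\btheta,\mathbf{0})>0$ for each of these weights form a set of Hausdorff dimension $2$.
\end{thm}
An interval of weights behaves differently. The following is a consequence of \cite[Section 10]{EKL}:
\begin{thm}\label{thm:EKL}
The vectors $\btheta\in\RR^2$ which are uniformly badly approximable for some interval of weights form a set of Hausdorff dimension $0$.
\end{thm}
No such real vector is known. In this work we show that they are plentiful once $\QQ$ is replaced by a cubic field or by $\Fq(t)$.

\subsection{The Number Fields and Function Fields Analogues}\label{subsec:analogues}
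We consider two cases:
\begin{itemize}
\item[(N)] $F$ is a number field, $\OO$ is its ring of integers and $K=F\otimes\RR$. For $x\in K$ let $|x|=\max_\sigma|\sigma(x)|$, where $\sigma$ runs over the embeddings of $F$ in $\CC$. Fix a rational prime $p$, and let $|N|_p=p^{-j}$ if $p^j$ is the largest power of $p$ which divides $N\in\OO$.
\item[(F)] $F=\Fq(t)$, $\OO=\Fq[t]$ and $K=\Fq((1/t))$, with $|x|=q^{\deg x}$. Here $|N|_p$ stands for the $t$-adic absolute value $q^{-\ord_tN}$.
\end{itemize}
In both cases $\OO$ is a lattice in $K$, and we put $\fr{x}\myeq\dist(x,\OO)$. With $N$ ranging over $\OO$, both \eqref{eq:constant} and \eqref{eq:littlewood} make sense for vectors over $K$. So does the mixed Littlewood conjecture of de Mathan and Teuli\'e \cite{dMT}, according to which
\begin{equation}\label{eq:mixed}
\inf_{N\neq0}|N|\cdot|N|_p\cdot\fr{N\theta}=0
\end{equation}
for every $\theta$.

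\subsection{Previous Works}
Over $\QQ$, the exceptions to \eqref{eq:littlewood} and to \eqref{eq:mixed} have dimension zero \cite{EKL,EK}. Badly approximable vectors over number fields are studied in \cite{EGL}, among other places. Closest to our construction are \cite{BG,Hi}, where anisotropic Hermitian forms are shown to produce whole circles of badly approximable complex numbers.

Davenport and Lewis \cite{DL} disproved \eqref{eq:littlewood} for Laurent series over an infinite field. Over finite fields, the first counterexample to \eqref{eq:mixed} was found in characteristic $3$ by Adiceam, Nesharim and Lunnon \cite{ANL}. The best result is due to Lai and Sprang \cite{LS}:
\begin{thm}
In case \textup{(F)} with $q$ odd, there exists $\theta\in K$ for which \eqref{eq:mixed} fails.
\end{thm}
In case (F), \eqref{eq:mixed} is open for even $q$, and \eqref{eq:littlewood} is open for every $q$ (see \cite{Ho}). For the related dynamics we refer to \cite{ELM}, where the role of subfields is apparent, and to \cite{HS}, which gives a bounded non closed diagonal orbit in dimension four.

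\subsection{Main Results}
\begin{thm}\label{thm:cubic}
Let $F$ be a cubic number field or $\Fq(t)$. There exist $\btheta\in K^2$ and $\eta,c>0$ such that
\[
\max\left(|N|^{r}\fr{N\theta^1},\,|N|^{1-r}\fr{N\theta^2}\right)\geq c
\]
for all $0\neq N\in\OO$ and all $r\in\left[\frac12-\eta,\frac12+\eta\right]$. In particular,
\[
|N|\cdot\fr{N\theta^1}\cdot\fr{N\theta^2}\geq c^2\quad\text{whenever}\quad|N|^{-2\eta}\leq\frac{\fr{N\theta^1}}{\fr{N\theta^2}}\leq|N|^{2\eta}.
\]
The set of such $\btheta$ has Hausdorff dimension at least $\frac13\dim K^2$.
\end{thm}

\begin{thm}\label{thm:quadratic}
Let $F$ be a quadratic number field or $\Fq(t)$. There exist $\theta\in K$ and $\eta,c>0$ such that
\[
|N|\cdot|N|_p\cdot\fr{N\theta}\geq c
\]
for all $0\neq N\in\OO$ with $|N|_p\geq|N|^{-\eta}$. The set of such $\theta$ has Hausdorff dimension at least $\frac12\dim K$.
\end{thm}

Both are special cases of one statement. Let $W_d(\eta)$ be the set of $\btheta\in K^d$ for which
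\begin{equation}\label{eq:W}
\inf_{\br}\inf_{0\neq N\in\OO}\max_{1\leq i\leq d}\Big(|N|\cdot\max\left(|N|_p,|N|^{-\eta}\right)\Big)^{r^i}\fr{N\theta^i}>0,
\end{equation}
where $\br$ runs over the weights with $\left|r^i-\frac1d\right|\leq\eta$ for all $i$.

\begin{thm}\label{thm:general}
Let $d\geq1$. In case \textup{(N)}, assume that $d+1$ divides $[F:\QQ]$ and that infinitely many rational primes remain prime in $F$. Then
\[
\lim_{\eta\to0}\dim W_d(\eta)\geq
\begin{cases}
d&\text{in case \textup{(N)}},\\
\frac{d}{d+1}&\text{in case \textup{(F)}}.
\end{cases}
\]
\end{thm}

These results show that Theorem~\ref{thm:EKL} does not extend to cubic fields. They fall short of disproving \eqref{eq:littlewood} or \eqref{eq:mixed} themselves: our $\eta$ is small, and we have no control on the remaining weights.

\begin{remark}
Choosing a basis of $\OO$ turns Theorem~\ref{thm:cubic} into a statement over $\ZZ$. There are commuting real $3\times3$ matrices $A_1,A_2$ such that
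\[
\max\left(|\mathbf{x}|^r\dist(A_1\mathbf{x},\ZZ^3),\,|\mathbf{x}|^{1-r}\dist(A_2\mathbf{x},\ZZ^3)\right)
\]
is bounded away from zero over all $\mathbf{0}\neq\mathbf{x}\in\ZZ^3$ and all $r$ in an interval.
\end{remark}

\begin{remark}
In case (F), any $\btheta\in W_d(\eta)$ is uniformly badly approximable for all the generalized weights $\mathbf{g}$ of \cite{BNP} which satisfy $|g^i(h)-h/d|\leq\eta h+1$ for all $i$ and $h$. Indeed, for $\deg N=h$ apply \eqref{eq:W} with $r^i=\frac1d+\frac{\eta}{\eta h+1}\left(g^i(h)-\frac hd\right)$, and note that $|r^ih-g^i(h)|\leq1$.
\end{remark}

The idea of the proof is as follows. A division algebra which is split by $F$ gives compact sets of lattices which are invariant under the flows of all weights at once. The lattice of $\btheta$ never lies in such a set. To serve a cone of weights, however, it is enough that its trajectory for the standard weight approach these sets exponentially fast. The obstacle is the part of the error which the flow neither expands nor contracts. We cancel it by moving through several compact orbits with a common point, each of which removes one component of the error.

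\section{Measure and Dimension}\label{sec:dimension}
From now on $d$ and $F$ are as in Theorem~\ref{thm:general}, and $n\myeq d+1$. Vectors are measured in the maximum norm.

\subsection{The ground field}
We view $F$ as an extension of a field $k$, with ring of integers $R$ and completion $k_\infty\subseteq K$:
\[
\begin{array}{l|lllll}
 & s & k & R & k_\infty & \beta\\ \hline
\text{(N)} & 2 & \QQ & \ZZ & \RR & 1\\
\text{(F)} & t^n & \Fq(s) & \Fq[s] & \Fq((1/s)) & 1/n
\end{array}
\]
In both cases $K=F\otimes_kk_\infty$. Put $Q\myeq|s|^n$. The number $\beta$ is the dimension of $k_\infty$, in the sense that
\begin{equation}\label{eq:count}
X^\beta\leq\#\left\{x\in R\sep|x|\leq X\right\}\ll X^\beta\qquad(X\geq1).
\end{equation}
The lower bound claimed in Theorem~\ref{thm:general} is $d\beta$.

\subsection{A Cantor construction in $K^d$}
Given integers $e_0\geq1$ and $M\geq\lambda\geq3$, define for $\nu\geq0$
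\begin{equation}\label{eq:scales}
e_\nu=2^\nu e_0,\qquad h_\nu=M(e_\nu-e_0),\qquad\Psi_\nu=\left\{\bpsi\in s^{-n\lambda e_\nu}R^d\sep|\bpsi|\leq Q^{-e_\nu}\right\}.
\end{equation}
Distinct points of $\Psi_\nu$ are at distance at least $Q^{-\lambda e_\nu}$ from each other.

\begin{lemma}\label{lem:cantor}
Let $\Theta:\prod_{\nu\geq0}\Psi_\nu\to K^d$ and $c>0$. Assume that whenever two sequences first differ at the index $\nu$, where their terms are $\bpsi$ and $\bpsi'$, their images are at distance at least $cQ^{-h_\nu}|\bpsi-\bpsi'|$. Then the image of $\Theta$ has Hausdorff dimension at least
\[
\alpha\myeq d\beta\,\frac{\lambda-1}{M+1}.
\]
\end{lemma}
\begin{proof}
Let $\mu$ be the product of the uniform probability measures, regarded as an outer measure. It is enough to show that $\mu(\Theta^{-1}U)\ll\rho^\alpha$ for every set $U$ of diameter at most $\rho$, for small $\rho>0$.

Let $\nu$ be the least index with $cQ^{-h_\nu-\lambda e_\nu}\leq\rho$. All the sequences in $\Theta^{-1}U$ agree before the index $\nu$. Their terms of index $\nu$ lie within $\rho Q^{h_\nu}/c$ of each other, so by \eqref{eq:count} they take $\ll(\rho Q^{h_\nu+\lambda e_\nu})^{d\beta}$ values. Also $\#\Psi_i\geq Q^{d\beta(\lambda-1)e_i}$ and $\sum_{i<\nu}e_i=e_\nu-e_0$. Since $\alpha\leq d\beta$, we get
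\[
\mu(\Theta^{-1}U)\ll Q^{-d\beta(\lambda-1)e_\nu}\min\left(1,(\rho Q^{h_\nu+e_\nu})^{d\beta}\right)\leq Q^{-d\beta(\lambda-1)e_\nu}\left(\rho Q^{(M+1)e_\nu}\right)^\alpha=\rho^\alpha.\qedhere
\]
\end{proof}

\section{Switching Between Compact Orbits}\label{sec:orbits}

\subsection{The Corresponding Lattice of a Vector in $K^d$}
In case (F) put $p=s$. In both cases let $k_p$ be the completion of $k$ at $p$, and set
\[
K_p=F\otimes_kk_p,\qquad k_S=k_\infty\times k_p,\qquad K_S=K\times K_p,\qquad\OO_S=\OO[1/p].
\]
The function $|\cdot|_p$ extends to a submultiplicative norm on $K_p$, and $|p|_p=|p|^{-1}$. The ring $K_S$ is a product of local fields. We embed $F$ in it diagonally, with dense image.

Let $G=\GL_n(K_S)$, with rows and columns indexed by $0,\ldots,d$. For a matrix $x=(x_\infty,x_p)$, let $\|x\|$ be the largest sum of the norms of the entries in a row of $x_\infty$ or of $x_p$. This norm is submultiplicative. For $\varepsilon\leq\frac12$ put
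\[
B(\varepsilon)\myeq\left\{x\sep\|x-1\|\leq\varepsilon\right\}\subseteq G.
\]
If $x\in B(\varepsilon)$ then $\|x^{-1}-1\|\leq2\varepsilon$, and $\|yxy^{-1}-1\|\leq\|y\|\|y^{-1}\|\varepsilon$ for all $y\in G$. We write $B(O(\varepsilon))$ for $B(C\varepsilon)$ with an unspecified constant $C$.

A \textit{lattice} is a set $\Lambda=x\OO_S^n\subseteq K_S^n$ with $x\in G$. Define
\[
\delta(\Lambda)\myeq\inf\left\{|\bv_\infty|\cdot|\bv_p|_p\sep\mathbf{0}\neq\bv\in\Lambda\right\}.
\]
Multiplying $\bv$ by $p$ does not change this product. By scaling into $\OO^n\setminus p\OO^n$ we see that $\delta(\OO_S^n)>0$. Moreover,
\begin{equation}\label{eq:delta}
\delta(x\Lambda)\geq\|x^{-1}\|^{-2}\delta(\Lambda).
\end{equation}

Let $H=\SL_n(k_S)\subseteq G$, and let $A$ be the group of diagonal matrices in $H$. For $\btheta\in K^d$ define
\[
u_{\btheta}=\left(\begin{pmatrix}1&0\\\btheta&I_d\end{pmatrix},1\right),\qquad g=\left(\diag(s^{-d},s,\ldots,s),1\right)\in A,
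\]
so that $gu_{\btheta}g^{-1}=u_{s^n\btheta}$. We use the following form of Dani's correspondence \cite{Da}.

\begin{lemma}\label{lem:dani}
Let $0<\kappa\leq1$ and $\delta_1>0$. Assume that $\delta(ag^hu_{\btheta}\OO_S^n)\geq\delta_1$ for all integers $h\geq0$ and all $a\in A$ with $\|a\|\|a^{-1}\|\leq|s|^{\kappa h}$. Then $\btheta\in W_d(\eta)$ for $\eta=\kappa/(5d)$.
\end{lemma}
\begin{proof}
Let $N$ and $\br$ be as in \eqref{eq:W}. The implied constants below depend on neither. Let $f\geq0$ be the largest integer with $|p|^{-nf}\geq\max(|N|_p,|N|^{-\eta})$, and put $T=|N||p|^{-nf}$. Then $|N|^{1-\eta}\leq T\leq|N|$, and we have to show that
\begin{equation}\label{eq:goal}
\max_iT^{r^i}\fr{N\theta^i}\gg1.
\end{equation}
Let $h$ be the least integer with $|s|^{-dh}|N|<\delta_1|p|^f$. Then $|s|^h\asymp T^{1/d}|p|^f\geq|N|^{1/(2d)}$. Choose integers $f_1,\ldots,f_d$ with sum zero and $|s|^{f_i}\asymp T^{r^i-1/d}$, and let
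\[
a=\left(\diag(1,s^{f_1},\ldots,s^{f_d}),\,\diag(p^{-df},p^f,\ldots,p^f)\right)\in A.
\]
We have $\|a\|\|a^{-1}\|\ll|N|^{2\eta}$. As $2\eta<\kappa/(2d)$, the assumption applies to $a$ and $h$ once $|N|$ is large.

Take $\bv=(N,N_1,\ldots,N_d)^t\in\OO^n$ with $|N\theta^i+N_i|=\fr{N\theta^i}$. The $p$-component of $ag^hu_{\btheta}\bv$ has norm at most $|p|^{-f}$. Therefore
\[
\max\left(|s|^{-dh}|N|,\,\max_i|s|^{h+f_i}\fr{N\theta^i}\right)\geq\delta_1|p|^f.
\]
The first term is smaller than the right hand side, and $|s|^{h+f_i}\asymp T^{r^i}|p|^f$. This proves \eqref{eq:goal} for large $|N|$. By passing to multiples of $N$, it also shows that $N\btheta\notin\OO^d$ for every $N\neq0$. This takes care of the finitely many remaining $N$.
\end{proof}

Let $P$ be the group of $x\in G$ for which the entries $(i,0)$ of $x_\infty$ vanish for all $i\geq1$. Let $L\subseteq P$ be the subgroup in which the entries $(0,i)$ of $x_\infty$ vanish as well. Thus $L$ commutes with $g$. For $y\in P$, let $\ell(y)\in L$ be obtained by replacing the latter entries by zero. Conjugation by $g$ multiplies these entries by $s^{-n}$. Hence, for $y\in P\cap B(\varepsilon)$ and $h\geq0$,
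\begin{equation}\label{eq:contract}
g^hyg^{-h},\ \ell(y)\in B(\varepsilon),\qquad\left\|g^hyg^{-h}-\ell(y)\right\|\leq Q^{-h}\varepsilon.
\end{equation}
For $x\in B(\varepsilon)$ with $\varepsilon$ small, write $x_\infty=(x_{ij})$ and put $\Phi(x)\myeq-x_{00}^{-1}(x_{10},\ldots,x_{d0})^t$. Then
\begin{equation}\label{eq:decompose}
|\Phi(x)|\leq2\varepsilon,\qquad u_{\Phi(x)}x\in P\cap B(O(\varepsilon)).
\end{equation}
The $i$-th coordinate of $\Phi(xu_{-\bpsi})$ is $\big(\sum_{j\geq1}x_{ij}\psi^j-x_{i0}\big)\big/\big(x_{00}-\sum_{j\geq1}x_{0j}\psi^j\big)$. So for $|\bpsi|,|\bpsi'|\leq\varepsilon$,
\begin{equation}\label{eq:lipschitz}
\Phi(xu_{-\bpsi})-\Phi(xu_{-\bpsi'})=\bpsi-\bpsi'+O\left(\varepsilon|\bpsi-\bpsi'|\right).
\end{equation}

\subsection{Orbits Construction}\label{subsec:construction}
\begin{lemma}\label{lem:algebra}
There is a central division algebra $D$ of degree $n$ over $k$ which is split by each of $k_\infty$, $k_p$ and $F$.
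\end{lemma}
\begin{proof}
Infinitely many places of $k$ have only one place of $F$ above them. In case (N) this is assumed. In case (F), let $n'$ be the part of $n$ which is prime to $q$. Take any $j$ with $q^j\equiv1\pmod{n'}$, and a generator $\zeta$ of $\mathbb{F}_{q^j}^\times$. By Kummer theory, $X^{n'}-\zeta$ is irreducible over $\mathbb{F}_{q^j}$. So the minimal polynomial of $\zeta$ defines a place of $k$ of degree $j$ which remains prime in $\Fq(s^{1/n'})$, and $F$ is purely inseparable over this field.

Choose two such places, different from $\infty$ and $p$. Their local degree in $F$ is $[F:k]$, a multiple of $n$. By class field theory (see \cite[Chapters XII, XIII]{We}), there is a division algebra $D$ of degree $n$ with invariants $1/n$ and $-1/n$ at these places and $0$ elsewhere. Extension of scalars multiplies the invariants by the local degrees, so $D\otimes_kF$ is split.
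\end{proof}

Identify $D\otimes_kk_S$ with $\Mat_n(k_S)$. Since $D$ is dense in this algebra, it contains an element $\xi$ which has $n$ distinct eigenvalues in $k_\infty$ and $n$ distinct eigenvalues in $k_p$. After changing the identification, we may assume that $\xi$ is diagonal. Then
\[
D_F\myeq D\otimes_kF\subseteq\Mat_n(K_S),
\]
and the subalgebra $F[\xi]\subseteq D_F$ is dense in the algebra of diagonal matrices. For $\omega\in F[\xi]^\times$ put
\[
H_\omega\myeq\omega H\omega^{-1}.
\]
All these groups contain $A$. The next lemma shows that finitely many of them supply all the non diagonal directions in $L$.

\begin{lemma}\label{lem:factor}
There are $\omega_1,\ldots,\omega_m\in F[\xi]^\times$ with the following property. For every small $\varepsilon$ and every $l\in L\cap B(\varepsilon)$, there exist $l_i\in L\cap H_{\omega_i}\cap B(O(\varepsilon))$ such that $l\,l_1\cdots l_m$ is diagonal.
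\end{lemma}
\begin{proof}
For $i\neq j$, let $E_{ij}(y)$ be the elementary matrix with entry $y\in K_S$ at $(i,j)$. Clear the non diagonal entries of $l$ row by row. The entry $(i,j)$ of the current matrix $x$ is removed by right multiplication with $E_{ij}(y)$, where $y=-x_{ii}^{-1}x_{ij}=O(\varepsilon)$. If $i=0$ or $j=0$ then $y_\infty=0$, so all the matrices involved lie in $L$.

It remains to factor each $E_{ij}(y)$. Fix a basis of $F$ over $k$. By density, there are $[F:k]$ elements $\omega\in F[\xi]^\times$ whose ratios $\omega_{ii}/\omega_{jj}$ are so close to the elements of this basis that they form a basis of $K_S$ over $k_S$. Write $y=\sum_\omega y_\omega\omega_{ii}/\omega_{jj}$ with $y_\omega\in k_S$. Then $y_\omega=O(\varepsilon)$, and
\[
E_{ij}(y)=\prod_\omega\omega E_{ij}(y_\omega)\omega^{-1}.
\]
Each factor belongs to the corresponding $H_\omega$. It also belongs to $L$, because $y_\infty=0$ implies $(y_\omega)_\infty=0$.
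\end{proof}

Put $\omega_0=1$ and $\calt=\{\omega_0,\ldots,\omega_m\}$. Since $D_F\cong\Mat_n(F)$, the Skolem--Noether theorem, applied in each factor of $K_S$, gives $y\in G$ with
\begin{equation}\label{eq:adapted}
D_F=y\Mat_n(F)y^{-1}.
\end{equation}
We call $\Lambda_0=y\OO_S^n$ an \textit{adapted lattice}. The solutions of \eqref{eq:adapted} are invariant under right multiplication by $\GL_n(F)$, so they are dense in $G$. For an adapted lattice $\Lambda_0$, define
\[
\Omega\myeq\bigcup_{\omega\in\calt}H_\omega\Lambda_0,\qquad\Gamma\myeq\left\{x\in D\cap H\sep\omega x\omega^{-1}\Lambda_0=\Lambda_0\text{ for all }\omega\in\calt\right\}.
\]
Each $\omega^{-1}\Lambda_0$ is a finitely generated $R[1/p]$-module which spans the $D$-module $yF^n$ over $k$. Hence $\Gamma$ is the group of elements of reduced norm one in an $R[1/p]$-order of $D$. The following facts about such groups are well known.

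\begin{thm}\label{thm:mixing}
The group $\Gamma$ is a cocompact lattice in $H$. There is $\kappa_0>0$ such that for smooth real functions $f_1,f_2$ on the probability space $H/\Gamma$ and $j\geq0$,
\[
\left|\int f_1(g^{-j}x)f_2(x)\,dx-\int f_1\int f_2\right|\ll\exp(-\kappa_0j)\,\mathcal{S}(f_1)\mathcal{S}(f_2).
\]
In case \textup{(N)}, $\mathcal{S}$ is an $L^2$ Sobolev norm of fixed order along $\SL_n(\RR)$. In case \textup{(F)}, $\mathcal{S}(f)$ is $\|f\|_2$ times the square root of the dimension of the span of the translates of $f$ by $\SL_n(\Fq[[1/s]])$.
\end{thm}

For cocompactness, and for strong approximation, which makes $\SL_n(k_\infty)$ act ergodically, see \cite[Sections I.3 and II.6]{Ma}. In case (N) this action has a spectral gap, by property (T) if $n\geq3$ and by \cite{JL,Se} if $n=2$. The estimate then follows from \cite[Section 3]{KM}. In case (F) the upper left $\SL_2(k_\infty)$ acts on the functions of mean zero by a tempered representation. For $n\geq3$ this is Howe's argument with $\SL_2\ltimes k_\infty^2$ (cf.\ \cite[Chapter V]{HT}), and for $n=2$ it follows from \cite{JL,Dr}. The estimate then follows from \cite{CHH}, since $g^2$ is the product of $\diag(s^{-n},s^n)$ in that subgroup and an element of its centralizer.

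By cocompactness and \eqref{eq:delta}, there is $\delta_0>0$ such that
\begin{equation}\label{eq:Omega}
A\Omega=\Omega,\qquad\delta(\Lambda)\geq\delta_0\quad\text{for all }\Lambda\in\Omega.
\end{equation}

\subsection{Main Proposition}
In the rest of the paper, the constants implied by $O(\cdot)$, and the meaning of ``small'', do not depend on the adapted lattice $\Lambda_0$. Only $\delta_0$ and the constants $C_0$, $C_1$ and $J$ below depend on it.

We first show that one can travel between any two points of a compact orbit in logarithmic time, while a given displacement $l\in L$ is carried along.

\begin{lemma}\label{lem:leg}
There is $C_0>0$ with the following property. Let $\sigma>0$ be small, and let $j\geq C_0\log(1/\sigma)$ be an integer. Let $\omega\in\calt$, $\Lambda',\Lambda''\in H_\omega\Lambda_0$, $l\in L\cap B(\frac12)$ and $w\in B(\sigma)$. Then there exists $\bphi\in K^d$ with $|\bphi|=O(\sigma)$ such that
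\begin{enumerate}
\item $g^hu_{\bphi}wl\Lambda'\in B(O(\sigma))\,l\,\Omega$ for all $h\geq0$.
\item $g^ju_{\bphi}wl\Lambda'\in B(O(\sigma))\,l\,\Lambda''$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Lambda'=\omega x_1\omega^{-1}\Lambda_0$ and $\Lambda''=\omega x_2\omega^{-1}\Lambda_0$ with $x_1,x_2\in H$. Let $V=H\cap\omega^{-1}B(\sigma)\omega$. Since $H/\Gamma$ is compact, there are smooth functions $f_i\geq0$ of integral one, supported in $Vx_i\Gamma$, with $\mathcal{S}(f_i)\leq\sigma^{-C_1}$, where $C_1$ is independent of $x_i$ and $\sigma$. If $C_0$ is large enough, Theorem~\ref{thm:mixing} shows that $g^jVx_1\Gamma$ meets $Vx_2\Gamma$. Conjugate by $\omega$, which commutes with $g$, and recall that $\omega\Gamma\omega^{-1}$ fixes $\Lambda_0$. We obtain $b,b'\in H_\omega\cap B(\sigma)$ with
\[
g^jb\Lambda'=b'\Lambda''.
\]
Apply \eqref{eq:decompose} to $wlb^{-1}l^{-1}\in B(O(\sigma))$. This gives $\bphi=O(\sigma)$ and $w_1\in P\cap B(O(\sigma))$ with $u_{\bphi}wl=w_1lb$. As $l$ commutes with $g$,
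\[
g^hu_{\bphi}wl\Lambda'=\left(g^hw_1g^{-h}\right)l\left(g^hb\Lambda'\right).
\]
The first factor lies in $B(O(\sigma))$ by \eqref{eq:contract}, and $g^hb\Lambda'\in H_\omega\Lambda_0$. This proves the first assertion. For $h=j$ the right hand side is $(g^jw_1g^{-j})(lb'l^{-1})\,l\,\Lambda''$, which proves the second.
\end{proof}

The next proposition is the heart of the proof. It replaces an error $\varepsilon$ by $\varepsilon^2$ in time proportional to $\log(1/\varepsilon)$, while staying within $O(\varepsilon)$ of $\Omega$. The free parameter $\bpsi$ is the source of the dimension.

\begin{prop}\label{prop:main}
For every adapted lattice $\Lambda_0$ there is an integer $J\geq1$ with the following property. Let $\lambda\geq3$ be an integer and $M=\lambda+(m+1)J$. Let $\varepsilon=Q^{-e}$ be small, with $e$ an integer. Then for every $x\in B(\varepsilon)$ and every $\bpsi\in k_\infty^d$ with $|\bpsi|\leq\varepsilon$, there exists $\bphi\in K^d$ such that
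\begin{enumerate}
\item\label{it:close} $|\bphi-\Phi(xu_{-\bpsi})|\leq\varepsilon^2Q^{-\lambda e}$. In particular, $|\bphi|=O(\varepsilon)$.
\item\label{it:stay} $g^hu_{\bphi}x\Lambda_0\in B(O(\varepsilon))\Omega$ for $0\leq h\leq Me$.
\item\label{it:end} $g^{Me}u_{\bphi}x\Lambda_0=zx'\Lambda_0$, where $z\in B(O(\varepsilon))$ is diagonal and $x'\in B(\varepsilon^2)$.
\end{enumerate}
The implied constants, and the required smallness of $\varepsilon$, do not depend on $\lambda$.
\end{prop}
\begin{proof}
Take an integer $J\geq3C_0\log Q$, and put $\tau_i=(\lambda+iJ)e$, so that $\tau_{m+1}=Me$.

\medskip\noindent\textit{Step 1: The free part.}
Let $\bphi_*=\Phi(xu_{-\bpsi})$. By \eqref{eq:decompose}, $y=u_{\bphi_*}xu_{-\bpsi}$ lies in $P\cap B(O(\varepsilon))$. Since $u_{\bpsi}\in H$, we get from \eqref{eq:contract} that
\begin{equation}\label{eq:free}
g^hu_{\bphi_*}x\Lambda_0=\left(g^hyg^{-h}\right)g^hu_{\bpsi}\Lambda_0\in B(O(\varepsilon))\Omega
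\end{equation}
for all $h\geq0$. Put $l=\ell(y)$ and $\Lambda_1=g^{\tau_0}u_{\bpsi}\Lambda_0\in H\Lambda_0$. As $Q^{-\tau_0}\leq\varepsilon^3$, for $h=\tau_0$ the lattice \eqref{eq:free} has the form $w_0l\Lambda_1$ with $w_0\in B(\varepsilon^3)$.

\medskip\noindent\textit{Step 2: Returning to $\Lambda_0$.}
Apply Lemma~\ref{lem:leg} with $\sigma=\varepsilon^3$, $j=Je$, $\omega=\omega_0$, $\Lambda'=\Lambda_1$ and $\Lambda''=\Lambda_0$. It gives $\bphi_0=O(\varepsilon^3)$ and $w_1\in B(O(\varepsilon^3))$ with
\[
g^{Je}u_{\bphi_0}w_0l\Lambda_1=w_1l\Lambda_0.
\]

\noindent\textit{Step 3: Cancelling $l$.}
Let $l_1,\ldots,l_m$ be given by Lemma~\ref{lem:factor}. The products $l\,l_1\cdots l_i$ lie in $L\cap B(O(\varepsilon))$, and $z=l\,l_1\cdots l_m$ is diagonal. For $i=1,\ldots,m$ in turn, apply Lemma~\ref{lem:leg} with the displacement $l\,l_1\cdots l_{i-1}$ and with
\[
j=Je,\qquad\omega=\omega_i,\qquad\Lambda'=\Lambda_0,\qquad\Lambda''=l_i\Lambda_0.
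\]
Here $\sigma\geq\varepsilon^3$ is a constant multiple of $\varepsilon^3$ for which $w_i\in B(\sigma)$. We obtain $\bphi_i=O(\varepsilon^3)$ and $w_{i+1}\in B(O(\varepsilon^3))$ with
\[
g^{Je}u_{\bphi_i}w_i\,(l\,l_1\cdots l_{i-1})\Lambda_0=w_{i+1}\,(l\,l_1\cdots l_i)\Lambda_0.
\]
The last lattice obtained is $w_{m+1}z\Lambda_0=zx'\Lambda_0$, where $x'=z^{-1}w_{m+1}z\in B(\varepsilon^2)$ for small $\varepsilon$.

\medskip\noindent\textit{Step 4: Adding the corrections.}
Define
\[
\bphi=\bphi_*+\sum_{i=0}^ms^{-n\tau_i}\bphi_i.
\]
Then (\ref{it:close}) holds for small $\varepsilon$. From $g^{\tau_i}u_{s^{-n\tau_i}\bphi_i}=u_{\bphi_i}g^{\tau_i}$ we get
\[
g^{Me}u_{\bphi}=\left(g^{Je}u_{\bphi_m}\right)\cdots\left(g^{Je}u_{\bphi_0}\right)g^{\tau_0}u_{\bphi_*},
\]
which proves (\ref{it:end}). Finally, fix $0\leq h\leq Me$, and let $\bphi'$ be obtained from $\bphi$ by omitting the terms with $\tau_i>h$. By \eqref{eq:free} and the first assertion of Lemma~\ref{lem:leg}, we have $g^hu_{\bphi'}x\Lambda_0\in B(O(\varepsilon))\Omega$. Restoring the omitted terms multiplies this lattice by $u_{s^{nh}(\bphi-\bphi')}\in B(O(\varepsilon^3))$. This proves (\ref{it:stay}).
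\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix a large integer $e_0$, and let $\varepsilon_\nu=Q^{-e_\nu}$ with $e_\nu=2^\nu e_0$. Thus $\varepsilon_{\nu+1}=\varepsilon_\nu^2$. All the requirements on $e_0$ below are independent of $\Lambda_0$ and $\lambda$. Next, choose a solution $y$ of \eqref{eq:adapted} with $y^{-1}\in B(\varepsilon_0)$, and let $\Lambda_0=y\OO_S^n$. This determines $J$. Let $\lambda\geq3$ be any integer, put $M=\lambda+(m+1)J$, and use the notation \eqref{eq:scales}. Note that $h_{\nu+1}=h_\nu+Me_\nu$.

Given a sequence $(\bpsi_\nu)\in\prod\Psi_\nu$, we construct vectors $\btheta_\nu\in K^d$, diagonal matrices $z_\nu\in B(\frac12)$ and matrices $x_\nu\in B(\varepsilon_\nu)$, depending only on $\bpsi_0,\ldots,\bpsi_{\nu-1}$, such that
\begin{equation}\label{eq:induction}
g^{h_\nu}u_{\btheta_\nu}\OO_S^n=z_\nu x_\nu\Lambda_0.
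\end{equation}
Start with $\btheta_0=\mathbf{0}$, $z_0=1$ and $x_0=y^{-1}$. At stage $\nu$, apply Proposition~\ref{prop:main} to $e_\nu$, $x_\nu$ and $\bpsi_\nu$, and obtain $\bphi$, $z$ and $x'$. Define $z_\nu*\bphi\in K^d$ by $z_\nu u_{\bphi}z_\nu^{-1}=u_{z_\nu*\bphi}$. This is a linear map of $\bphi$, which changes norms by a factor between $\frac13$ and $3$. Put
\[
\btheta_{\nu+1}=\btheta_\nu+s^{-nh_\nu}(z_\nu*\bphi),\qquad z_{\nu+1}=z_\nu z,\qquad x_{\nu+1}=x'.
\]
By \eqref{eq:induction}, for every $h$,
\begin{equation}\label{eq:stage}
g^hu_{\btheta_{\nu+1}}\OO_S^n=z_\nu\,g^{h-h_\nu}u_{\bphi}x_\nu\Lambda_0.
\end{equation}
For $h=h_{\nu+1}$ this is \eqref{eq:induction} at the next stage. Also $z_{\nu+1}\in B(\frac12)$, because $\prod_\nu(1+O(\varepsilon_\nu))\leq\frac32$ when $e_0$ is large. The vectors $\btheta_\nu$ converge to a limit $\btheta=\Theta((\bpsi_\nu))$, and
\begin{equation}\label{eq:tail}
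|\btheta-\btheta_{\nu+1}|=O\left(\varepsilon_{\nu+1}Q^{-h_{\nu+1}}\right).
\end{equation}

\medskip\noindent\textit{Claim 1:} $\btheta\in W_d\left(\frac{1}{20dM}\right)$.

Let $h\geq0$, and choose $\nu$ with $h_\nu\leq h\leq h_{\nu+1}$. By \eqref{eq:stage}, \eqref{eq:tail} and Proposition~\ref{prop:main}(\ref{it:stay}),
\[
g^hu_{\btheta}\OO_S^n=z_\nu w\Lambda,\qquad\text{with }w\in B(O(\varepsilon_\nu))\text{ and }\Lambda\in\Omega.
\]
Let $a\in A$ satisfy $\|a\|\|a^{-1}\|\leq|s|^{h/(4M)}$. Since $h\leq2Me_\nu$, this bound is at most $\varepsilon_\nu^{-1/2}$. Hence $awa^{-1}\in B(O(\varepsilon_\nu^{1/2}))\subseteq B(\frac12)$. As $a$ commutes with $z_\nu$, we get from \eqref{eq:delta} and \eqref{eq:Omega} that
\[
\delta\left(ag^hu_{\btheta}\OO_S^n\right)=\delta\left(z_\nu(awa^{-1})\,a\Lambda\right)\geq\delta_0/16.
\]
The claim follows from Lemma~\ref{lem:dani} with $\kappa=1/(4M)$.

\medskip\noindent\textit{Claim 2:} $\Theta$ satisfies the assumption of Lemma~\ref{lem:cantor}.

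Consider two sequences which first differ at the index $\nu$, with terms $\bpsi\neq\bpsi'$. They share $\btheta_\nu$, $z_\nu$ and $x_\nu$. Since $|\bpsi-\bpsi'|\geq Q^{-\lambda e_\nu}$, Proposition~\ref{prop:main}(\ref{it:close}) and \eqref{eq:lipschitz} give $|\bphi-\bphi'|\geq\frac12|\bpsi-\bpsi'|$. Therefore
\[
|\btheta_{\nu+1}-\btheta'_{\nu+1}|\geq\tfrac16Q^{-h_\nu}|\bpsi-\bpsi'|.
\]
As $M\geq\lambda$, the error \eqref{eq:tail} is $O(\varepsilon_0Q^{-h_\nu}|\bpsi-\bpsi'|)$. So $|\btheta-\btheta'|\geq\frac1{12}Q^{-h_\nu}|\bpsi-\bpsi'|$ when $e_0$ is large.

\medskip
The two claims and Lemma~\ref{lem:cantor} yield
\[
\dim W_d\left(\frac1{20dM}\right)\geq d\beta\,\frac{\lambda-1}{\lambda+(m+1)J+1}.
\]
The sets $W_d(\eta)$ increase as $\eta$ decreases, and letting $\lambda\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:cubic} and \ref{thm:quadratic}]
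A transitive permutation group of prime degree contains a full cycle. So by Chebotarev's theorem, infinitely many primes remain prime in any quadratic or cubic field. Theorem~\ref{thm:general} therefore applies, with $d=2$ for Theorem~\ref{thm:cubic} and with $d=1$ for Theorem~\ref{thm:quadratic}. In all these cases $d\beta=\frac1{d+1}\dim K^d$.

For $d=1$, restricting \eqref{eq:W} to $|N|_p\geq|N|^{-\eta}$ gives Theorem~\ref{thm:quadratic}. For $d=2$, the first inequality of Theorem~\ref{thm:cubic} follows from \eqref{eq:W}, because $\max(|N|_p,|N|^{-\eta})\leq1$. For the second one, the condition on the ratio provides $r\in\left[\frac12-\eta,\frac12+\eta\right]$ with $|N|^r\fr{N\theta^1}=|N|^{1-r}\fr{N\theta^2}$. Both sides are then at least $c$, and we multiply them.
\end{proof}

\begin{thebibliography}{CHH}
\bibitem[ANL]{ANL} F.~Adiceam, E.~Nesharim and F.~Lunnon, On the $t$-adic Littlewood conjecture, \textit{Duke Math. J.} 170 (2021).
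\bibitem[An]{An} J.~An, 2-dimensional badly approximable vectors and Schmidt's game, \textit{Duke Math. J.} 165 (2016).
\bibitem[BPV]{BPV} D.~Badziahin, A.~Pollington and S.~Velani, On a problem in simultaneous Diophantine approximation: Schmidt's conjecture, \textit{Ann. of Math.} 174 (2011).
\bibitem[BNP]{BNP} E.~Bank, E.~Nesharim and S.~H.~Pedersen, Solution of Cassels' problem on a Diophantine constant over function fields, \textit{Int. Math. Res. Not.} (2017).
\bibitem[BG]{BG} W.~Bosma and D.~Gruenewald, Complex numbers with bounded partial quotients, \textit{J. Aust. Math. Soc.} 93 (2012).
\bibitem[CHH]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, Almost $L^2$ matrix coefficients, \textit{J. Reine Angew. Math.} 387 (1988).
\bibitem[Da]{Da} S.~G.~Dani, Divergent trajectories of flows on homogeneous spaces and Diophantine approximation, \textit{J. Reine Angew. Math.} 359 (1985).
\bibitem[DL]{DL} H.~Davenport and D.~J.~Lewis, An analogue of a problem of Littlewood, \textit{Michigan Math. J.} 10 (1963).
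\bibitem[dMT]{dMT} B.~de Mathan and O.~Teuli\'e, Probl\`emes diophantiens simultan\'es, \textit{Monatsh. Math.} 143 (2004).
\bibitem[Dr]{Dr} V.~G.~Drinfeld, The proof of Petersson's conjecture for $GL(2)$ over a global field of characteristic $p$, \textit{Funct. Anal. Appl.} 22 (1988).
\bibitem[EGL]{EGL} M.~Einsiedler, A.~Ghosh and B.~Lytle, Badly approximable vectors, $C^1$ curves and number fields, \textit{Ergodic Theory Dynam. Systems} 36 (2016).
\bibitem[EKL]{EKL} M.~Einsiedler, A.~Katok and E.~Lindenstrauss, Invariant measures and the set of exceptions to Littlewood's conjecture, \textit{Ann. of Math.} 164 (2006).
\bibitem[EK]{EK} M.~Einsiedler and D.~Kleinbock, Measure rigidity and $p$-adic Littlewood-type problems, \textit{Compos. Math.} 143 (2007).
\bibitem[ELM]{ELM} M.~Einsiedler, E.~Lindenstrauss and A.~Mohammadi, Diagonal actions in positive characteristic, \textit{Duke Math. J.} 169 (2020).
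\bibitem[Hi]{Hi} R.~Hines, Badly approximable numbers over imaginary quadratic fields, \textit{Acta Arith.} 190 (2019).
\bibitem[Ho]{Ho} R.~Hofer, Hankel matrix decompositions and digital sequences over function fields, arXiv:2610.12691.
\bibitem[HT]{HT} R.~Howe and E.-C.~Tan, \textit{Non-Abelian Harmonic Analysis}, Springer, 1992.
\bibitem[HS]{HS} Q.~Huang and R.~Shi, Bounded diagonal orbits in homogeneous spaces over function fields, preprint (2025).
\bibitem[JL]{JL} H.~Jacquet and R.~P.~Langlands, \textit{Automorphic Forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem[KM]{KM} D.~Kleinbock and G.~A.~Margulis, Logarithm laws for flows on homogeneous spaces, \textit{Invent. Math.} 138 (1999).
\bibitem[LS]{LS} L.~Lai and J.~Sprang, On the $P(t)$-adic Littlewood conjecture in odd characteristics, arXiv:2606.00633.
\bibitem[Ma]{Ma} G.~A.~Margulis, \textit{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.
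\bibitem[Se]{Se} A.~Selberg, On the estimation of Fourier coefficients of modular forms, \textit{Proc. Sympos. Pure Math.} 8 (1965).
\bibitem[We]{We} A.~Weil, \textit{Basic Number Theory}, third edition, Springer, 1974.
\end{thebibliography}

\end{document}
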